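# The categorical local Langlands conjecture for $\mathrm{GL}_n$ over all local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the categorical local Langlands conjecture of Fargues–Scholze for $\mathrm{GL}_n$, with $\overline{\mathbf Q}_\ell$-coefficients, over every non-archimedean local field. Hansen and Mann proved it for $p$-adic fields, assuming a compatibility with Eisenstein series. We need no such assumption, and we include local function fields. There are three main ingredients:

- a Rankin–Selberg unfolding, which computes Ext groups on $\mathrm{Bun}_n$ in terms of representations of $W_F^d\rtimes S_d$;
- a way to deduce coherence from full faithfulness;
- cohomological bounds that are uniform in the Harder–Narasimhan stratum.

## 1. Introduction

### 1.1 Main results

Let $F$ be a non-archimedean local field of any characteristic, with residue field $\mathbf F_q$. Let $\ell\nmid q$ be a prime, and let $\Lambda\supseteq\overline{\mathbf Q}_\ell$ be an algebraically closed field. The conjecture of Fargues–Scholze [FS, X.1.4] compares two categories:

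- sheaves of $\Lambda$-modules on the stack $\mathrm{Bun}_n$ of rank $n$ bundles on the Fargues–Fontaine curve;
- ind-coherent sheaves on the stack $\mathrm{Par}_n$ of $n$-dimensional $L$-parameters over $\Lambda$.

The category $\mathrm{QCoh}(\mathrm{Par}_n)$ acts on $D(\mathrm{Bun}_n)$. Let $W_\psi=\text{c-ind}_{U(F)}^{\mathrm{GL}_n(F)}\psi$ be the Whittaker representation. As in [HM], put $a_\psi(\mathcal F)=\mathcal F*i_{1!}W_\psi$, and let $c_\psi$ be the right adjoint of $a_\psi$.

**Theorem 1.1.1.** *For every $F$ and $n$, the functor $c_\psi$ restricts to an equivalence*
$$D(\mathrm{Bun}_n)^\omega\xrightarrow{\ \sim\ }\mathrm{Coh}^{\rm qc}(\mathrm{Par}_n).$$
*Its ind-extension is a $\mathrm{QCoh}(\mathrm{Par}_n)$-linear equivalence $D(\mathrm{Bun}_n)\simeq\mathrm{IndCoh}(\mathrm{Par}_n)$ sending $i_{1!}W_\psi$ to $\mathcal O$.*

Hansen–Mann [HM, Theorem 1.1.1] prove this for $F$ $p$-adic, under the hypothesis (Eis) that $c_\psi$ commutes with Eisenstein functors. They leave equal characteristic open [HM, §1.13]. To our knowledge the full conjecture for $n\ge2$ was not known over any local function field, even conditionally.

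The geometric core is a form of Schur–Weyl duality. Call a sheaf *finite* if it is compact and ULA. For a finite sheaf $A$ supported in degree $d_0$, let $A(N)$ be its translate under $E\mapsto E(N)$, and put $d=d_0+nN$. Applying the standard Hecke operator $d$ times gives
$$\Phi_N(A)=\big(i_1^*T_{\mathrm{std}^{\boxtimes d}}A(N)\big)_{U,\psi},$$
a finite-dimensional complex of representations of $W_F^d\rtimes S_d$.

**Theorem 1.1.2.** *Let $A,B$ be finite sheaves in degree $d_0$, and let $i\in\mathbf Z$. For $N\gg0$, the functor $\Phi_N$ induces an isomorphism*
$$\mathrm{Ext}^i(A,B)\simeq\mathrm{Ext}^i_{W_F^d}(\Phi_NA,\Phi_NB)^{S_d}.$$

Covering both characteristics also gives a categorical form of the Deligne–Kazhdan correspondence.

**Corollary 1.1.3.** *Let $F,F'$ be $m$-close local fields, $m\ge 1$. The summands of $D(\mathrm{Bun}_{n,F})$ and $D(\mathrm{Bun}_{n,F'})$ over parameters trivial on the $m$-th upper ramification group are equivalent, compatibly with the spectral actions and the Whittaker sheaves.*

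Indeed, Deligne's isomorphism [De] identifies the two open and closed substacks of parameters.

### 1.2 Summary of the proof

*Step 1: Unfolding (§3).* We pull the pairing of two sheaves back to the stack of bundles with a section and apply $n-1$ Fourier transforms. The main term is a pairing of Whittaker coefficients. The other terms come from constant terms, and they leave any fixed range of degrees as $N\to\infty$.

*Step 2: Full faithfulness (§4).* This gives Theorem 1.1.2. Letting $N\to\infty$ on the spectral side shows that $c_\psi$ is fully faithful on compact objects.

*Step 3: The structure sheaf (§5.2).* Full faithfulness and an Euler characteristic computation give $c_\psi(i_{1!}W_\psi)=\mathcal O$.

*Step 4: Coherence (§5.3).* We embed $\mathrm{Par}_n$ in a smooth stack. There, finiteness of endomorphisms forces the fibres of $c_\psi(A)$ to be finite-dimensional.

*Step 5: Essential surjectivity (§6).* We bound the weights in these fibres. The resulting degree estimates exhibit every coherent sheaf as a retract of some $c_\psi(A)$.

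### 1.3 Relation to other work

We take from [HM] the formulation of the conjecture and some foundations. We do not use their spectral finiteness theorem, or the results of [BCHN] and [BMK] on which their proof rests. Zou [Zo] treats an open locus of generic parameters, with integral coefficients. Zhu [Zh] proves a tame correspondence for the stack of isocrystals, and [GHILZ] compares the two automorphic categories.

Step 1 adapts ideas from geometric Langlands:

- the Fourier tower of Drinfeld and Laumon [La];
- the geometric Casselman–Shalika formula [FGV];
- Lysenko's local Rankin–Selberg method [Ly].

Beraldo's full faithfulness theorem for $\mathrm{GL}_n$ [Be] is the closest analogue there. The Fourier transform we use is due to Anschütz–Le Bras [AL], who introduced it with Laumon's construction in view. The use of $i^*i_*$ in §5 is a known device for complete intersections [DGI].

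### 1.4 What is not done

The full conjecture concerns integral coefficients and all quasisplit groups, and we prove neither extension. We use characteristic zero coefficients for $S_d$-invariants and for linear reductivity, and Step 1 is special to $\mathrm{GL}_n$. We bypass (Eis) and do not prove it.

### 1.5 Notation and conventions

We write $D(-)$ for Scholze's motivic sheaves [Sc], base changed to $\Lambda$ along the $\ell$-adic realization over $\overline{\mathbf F}_q$. This is the theory used in [HHS] and in [HM, §4], and on $\mathrm{Bun}_n$ it recovers $D_{\rm lis}$. The underlying constructions of [FS] and [Sc] allow any $F$; see also [LH2, Appendix B]. The theory has six operations, excision and v-descent, and isomorphisms can be checked at geometric points. We trivialize Tate twists and fix $\sqrt q$.

*Smooth* means cohomologically smooth. A smooth map $f$ is *contractible* if its relative homology is $\Lambda$. Then $f^*$ is fully faithful and $f_!\Lambda$ is inverse to the dualizing complex.

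Put $\langle A,B\rangle=\Gamma_c(A\otimes B)$ and $A^\vee=\mathcal Hom(A,\Lambda)$. Write $\mathrm{Div}^d=(\mathrm{Div}^1)^d$, and $\mathrm{Div}^{(d)}$ for the symmetric power. For a dominant weight put $|\mu|=\sum_{i<j}(\mu_i-\mu_j)$, and define $|b|$ in the same way from the slopes of $b$. We often drop $\psi$.

## 2. Automorphic preparations

### 2.1 Known results

Put $\mathcal D=D(\mathrm{Bun}_n)$. We use the following facts.

**(P1)** [Sc, §3] The category $\mathcal D$ is compactly generated. The stratum of $b$ has dimension $-|b|$, and its sheaves form $D(G_b(F))$. A sheaf is compact exactly when it has finite support and compact stalks. The functor $i_b^*$ has a left adjoint $i_{b\sharp}$, with values supported on generizations of $b$.

Bernstein–Zelevinsky duality satisfies $\mathrm{RHom}(\mathbf DA,B)=\langle A,B\rangle$. Hence, if $\Pi$ is finitely generated projective, then $\mathbf Di_{b\sharp}\Pi=i_{b!}\Pi'[-2|b|]$ with $\Pi'$ of the same kind. For finite $B$ we have $\mathrm{RHom}(A,B)=\langle A,B^\vee\rangle^\vee$.

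**(P2)** [FS, VIII–X], [Sc], [HM, §§4.3–4.6] Hecke operators preserve compact and ULA sheaves. The duality $\mathbf D$ permutes them, and is semilinear over $\mathcal O(\mathrm{Par}_n)$ for the contragredient involution. We have $\mathcal D=\prod_X\mathcal D_X$ over the components $X$ of $\mathrm{Par}_n$, and a compact object meets finitely many factors.

Each $X$ is a component of the derived stack $\mathrm{Map}(B\mathsf W,B\mathrm{GL}_n)$, where $\mathsf W$ is a discretization of a quotient of $W_F$. Let $\mathcal V$ be the tautological bundle, dualized if necessary so that $(\mathcal V*A)(E)$ is the cohomology of $A$ on the modifications $E\subset E'$ of length one. Then $A(N)\simeq(\det\mathcal V)^{-N}*A$.

The Hecke operator $T_{\mathrm{std}^{\boxtimes d}}$ lands in $\mathcal D\otimes D(\mathrm{Div}^1)^{\otimes d}$. Its restriction to $\mathsf W^d$ is the action of $\mathcal V^{\otimes d}$, compatibly with $S_d$. For finite-dimensional complexes, Ext groups over $\mathrm{Div}^d$, $W_F^d$ and $\mathsf W^d$ agree.

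**(P3)** Fargues–Scholze parameters for the groups $G_b$ agree with the classical ones: see [FS, IX.7], [HKW] and, in characteristic $p$, [LH1]. Put $Z=\mathcal O(X)$, a regular domain. It follows that finitely many Bernstein blocks of each $G_b(F)$ lie over $X$, and that their centres are finite over $Z$. Also, every maximal ideal of $Z$ is the parameter of a generic irreducible representation.

By Bernstein's finiteness theorems, $\mathrm{RHom}(A,B)$ is therefore perfect over $Z$ for compact $A,B\in\mathcal D_X$. Such an $A$ is finite exactly when an ideal of finite codimension kills it.

**(P4)** [HHS, Theorem 1.2.1] For any reductive group, the normalized constant term $\mathrm{CT}_{P!}$, restricted to a component of $\mathrm{Bun}_M$, preserves finite sheaves. Moreover $\mathrm{CT}_{P!}(B^\vee)\simeq(\mathrm{CT}_{P^-!}B)^\vee$.

### 2.2 The Whittaker sheaf

For $p$-adic fields the next lemma is known for all groups; see [HM, §5.1]. For $G=\mathrm{GL}_n(F)$ the following proof works in any characteristic.

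**Lemma 2.2.1.** *On each Bernstein block, $W_\psi$ is finitely generated projective, and $\mathrm{Hom}(W_\psi,\pi)\simeq\pi_{U,\psi}$ naturally in $\pi$.*

*Proof.* The functor $\pi\mapsto\pi_{U,\psi}=W_{\psi^{-1}}\otimes_G\pi$ is exact. By the Leibniz rule for derivatives [BZ], it sends the progenerator induced from a universal unramified twist of a supercuspidal to a finite module over the centre. So the relevant component of $W_{\psi^{-1}}$ corresponds to a finitely generated flat module over a noetherian algebra. It is therefore finitely generated projective, and our functor is corepresented by a finitely generated projective.

Let $P$ be the mirabolic subgroup. By [BZ], $\pi_{U,\psi}=\mathrm{Hom}_P(\text{c-ind}_U^P\psi,\pi)$. The modulus character of $P$ is trivial on $U$, so integration over $P\backslash G$ gives a natural map to $\mathrm{Hom}_G(W_\psi,\pi)$. It is injective, as one sees on functions supported near the identity coset.

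For irreducible $\pi$ both sides have the same dimension, by Gelfand–Kazhdan. A map of finitely generated projectives that induces a bijection on maps to every irreducible is an isomorphism. ∎

Let $\mathcal W$ be the $X$-component of $i_{1!}W_\psi$. It is compact, so $c$ preserves colimits and is $\mathrm{QCoh}$-linear. The lemma also shows that $\mathbf D\mathcal W$ is a component of $i_{1!}W_{\psi^{-1}}$, and that $(\pi^\vee)_{U,\psi^{-1}}=(\pi_{U,\psi})^\vee$ for $\pi$ of finite length.

### 2.3 Amplitude of Hecke operators

Let $\mathcal D^{\le0}$ be generated under colimits and extensions by the $i_{b\sharp}\Pi$ with $\Pi$ projective. If $A\in\mathcal D^{\le0}$ and $B$ has stalks in degrees $\ge0$, then $\mathrm{RHom}(A,B)$ lies in degrees $\geq0$.

**Lemma 2.3.1.** *We have $T_{V_\mu}\mathcal D^{\le0}\subset\mathcal D^{\le|\mu|}$.*

*Proof.* The representation $V_\mu$ is a summand of a tensor product of minuscule representations whose weights add up to $\mu$. So we may take $\mu$ minuscule.

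The generator $i_{b\sharp}\text{c-ind}_K\Lambda$ is the relative homology of a smooth chart of $\mathrm{Bun}_n$. After fixing the leg, its image under $T_{V_\mu}[|\mu|]$ is again the homology of a smooth map.

The homology of a smooth partially proper space over a geometric point realizes to degrees $\le0$. To see this, exhaust the space by relatively compact opens. The transition maps on homology are compact, so the colimit is unchanged if we replace each term by its $\ell$-completion, which is étale homology.

Thus both sheaves have stalks in degrees $\le0$. Finally, any $A$ with finite support and such stalks lies in $\mathcal D^{\le0}$. Indeed, take $b$ closed in its support, pass to the cone of $i_{b\sharp}i_b^*A\to A$, and induct. ∎

### 2.4 The Fourier transform

We use flat coherent sheaves on the curve as in [AL, §2], with torsion counted as having positive slope. For a perfect complex $\mathcal K$, let $\mathcal P(\mathcal K)$ be the Picard stack $\tau^{\le0}R\Gamma(\mathcal K)$. It is contractible in two cases:

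- $\mathcal K$ is a coherent sheaf with positive slopes;
- $\mathcal K=M^\vee[1]$ with $M$ flat coherent and $M^\vee$ its derived dual.

For a line bundle $\mathcal L$ of degree $e$, let $o(\mathcal L)$ be the pullback of $|\cdot|^{\pm1/2}[e]$ from $\mathrm{Bun}_1$. For the appropriate sign, in the cases we need,
$$\mathcal P(\mathcal K)\text{ has dualizing complex }o(\det\mathcal K)^2.\tag{2.1}$$
For vector bundles and their shifts this is due to Hamann–Imai [HI]. Both sides are additive in $\mathcal K$. The formula extends across the locus of sheaves with torsion by purity, since our universal bases are smooth. In particular $\mathrm{Div}^d$ has dualizing complex $o(\mathcal O(D))^2$, where $D$ is the universal divisor.

Let $L$ be the local system on $\mathcal P(\mathcal O[1])=*/F$ given by the additive character defining $\psi$. A map $\mathcal K\to\mathcal O[1]$ pulls it back to $\mathcal P(\mathcal K)$.

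**Lemma 2.4.1.** *Over a geometric point, let $\mathcal K$ be of one of the two kinds above, and let $\mathcal K\to\mathcal O[1]$ be nonzero. Then $\Gamma_c(\mathcal P(\mathcal K),L)=0$.*

*Proof.* By Künneth we may take $\mathcal K$ indecomposable. For $\mathcal K=\mathcal O[1]$, the claim is that a nontrivial character of $F$ has no homology.

Otherwise $\mathcal K$ is positive, or is $E[1]$ with $E$ negative. The fibre $\mathcal K'$ of our map is then positive, or a sum of a torsion sheaf and a shifted negative bundle. So $\mathcal P(\mathcal K')$ is contractible. The map $\mathcal P(\mathcal K)\to*/F$ is a base change of $*\to*/\mathcal P(\mathcal K')$. Hence the pushforward of $\Lambda$ is constant, and we are back in the first case. ∎

Let $M$ be flat coherent with nonnegative slopes over a base $S$. Put $\mathbb V=\mathcal P(M^\vee[1])$ and $\mathbb V^*=\mathcal P(M)$. Let $\mathrm{Four}^\pm:D(\mathbb V)\to D(\mathbb V^*)$ have kernel $L^{\pm1}\otimes o(\det M)$.

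**Proposition 2.4.2.** *The functor $\mathrm{Four}^+$ is an equivalence, with inverse the transpose of $\mathrm{Four}^-$. Hence $\langle A,B\rangle\simeq\langle\mathrm{Four}^+A,\mathrm{Four}^-B\rangle$.*

*Proof.* The diagonal of $\mathbb V^*$ is closed. By Lemma 2.4.1 and (2.1), the composite on $D(\mathbb V^*)$ is the identity. If $M$ is positive, $\mathbb V$ is separated too, and the same argument treats the other composite, as in [AL].

In general it remains to prove full faithfulness, v-locally on $S$. Two disjoint sections of $\mathcal O(1)$ give an exact sequence $0\to M\to M(1)^2\to M(2)\to0$. Thus $\mathbb V=[\mathbb V_1/\mathbb V_2]$ and $\mathbb V^*=\ker(\mathbb V_1^*\to\mathbb V_2^*)$, where the $\mathbb V_i$ belong to positive sheaves.

Pullback to $\mathbb V_1$ is fully faithful. By Lemma 2.4.1, following it by the transform for $\mathbb V_1$ gives the extension by zero of $\mathrm{Four}^+$, up to an invertible twist. ∎

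## 3. Unfolding

### 3.1 The Fourier tower

Fix $d\geq0$. Let $\mathfrak M_r$ be the stack of flat coherent sheaves with generic rank $r$, degree $d$ and nonnegative slopes. It is a smooth Artin stack: after twisting by $\mathcal O(1)$, charts are given by $(\mathcal O^j\hookrightarrow E)\mapsto E/\mathcal O^j$, with $E$ a positive bundle and $j$ large.

Let $\mathbb V_r,\mathbb V_r^*$ be the two Picard stacks over $\mathfrak M_r$. Let $\mathfrak M_r'\subset\mathbb V_r^*$ be the open locus of fibrewise injective sections. Then $\mathfrak M'_{r+1}=\mathbb V_r$. Let $\mathrm{Bun}'_n\subset\mathfrak M_n'$ be the locus of vector bundles, with projection $\pi$ to $\mathrm{Bun}_n$. Sheaves on $\mathrm{Bun}_n'$ are extended by zero.

Put $\mathcal Y=\mathbb V_0$. Applying $n-1$ times a Fourier transform followed by restriction to the open locus defines
$$\mathrm{Wh}^\pm:D(\mathfrak M_n')\to D(\mathcal Y).$$
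By Proposition 2.4.2, $\mathrm{Wh}^+$ has a fully faithful left adjoint $\mathrm{Wh}^!$, which is the transpose of $\mathrm{Wh}^-$.

Let $Q_k$ classify fibrewise injections $\mathcal O_k\to E$. Here $E$ is a vector bundle, and $\mathcal O_k$ has a full flag with trivialized graded pieces. Let $L$ also denote the product of the local systems attached to the $k-1$ adjacent extensions in $\mathcal O_k$. By base change, $k-1$ steps of the tower send $A\in D(\mathrm{Bun}_n')$ to the pushforward of
$$A\otimes L^{\pm1}\otimes o(\det E)^{k-1}$$
along the map $Q_k\to\mathbb V_{n-k}$ that records $E/\mathcal O_{k-1}$ and its section.

Put $J_n(A,B)=\langle\mathrm{Wh}^+A,\mathrm{Wh}^-B\rangle$. Let
$$\mathrm{CT}^m_k:D(\mathrm{Bun}'_n)\to D(\mathrm{Bun}_k'\times\mathrm{Bun}_{n-k})$$
be normalized $!$-integration over extensions $0\to E_k\to E\to E''\to0$. Here $\deg E_k=m$, the section lies in $E_k$, and $E''$ has nonnegative slopes. All of this makes sense with an auxiliary factor, over which the pairings also integrate.

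**Proposition 3.1.1.** *There is a natural map $J_n(A,B)\to\langle A,B\rangle$ for $A,B\in D(\mathfrak M'_n)$.*

1. *For $A,B\in D(\mathrm{Bun}'_n)$, its cone has a finite filtration with graded pieces $J_k(\mathrm{CT}_k^mA,\mathrm{CT}_k^mB)$, where $1\le k<n$ and $0\le m\le d$.*
2. *If $B\in D(\mathrm{Bun}'_n)$ has vanishing constant terms, the map is an isomorphism for every $A$.*

*Proof.* Apply Proposition 2.4.2 and excision at each step. This gives the map. Its cone is filtered by the pairings of the $k$-th transforms on the loci of $(M,\sigma)\in\mathbb V^*_{n-k}$ where $\sigma$ is torsion.

Stratify such a locus by the degree $m$ of the torsion subsheaf $T\subset M$. The strata are locally closed, as for Drinfeld's compactification [HHS]. A stratum maps to the stack of triples $(T,\sigma,E''=M/T)$. This map $s$ is a gerbe under the contractible group $\mathrm{Hom}(E'',T)$, so $s^*$ is an equivalence, and $s_!\Lambda=o(\det T)^{2(n-k)}$.

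Over the stratum, $\mathcal O_k$ has a saturation $E_k$ of degree $m$ with quotient $E''$. Composing pushforwards, $s_!$ of the $k$-th transform of $A$ is the $k$-th transform, in rank $k$, of the constant term of $A$, up to normalization. Share the factor $(s_!\Lambda)^{-1}$ between $A$ and $B$. Each is then normalized by
$$o(\det E)^k\,o(\det E_k)^{k-n}=o(\det E_k)^k\cdot o\big(\det(E''\otimes E_k^\vee)\big).$$
The two factors on the right are the normalizations of the rank $k$ tower and of $\mathrm{CT}^m_k$. One more use of Proposition 2.4.2 gives (1).

Under the hypothesis of (2), the transforms of $B$ vanish on all these strata. ∎

### 3.2 The degenerate terms

**Proposition 3.2.1.** *Let $A,B$ be finite sheaves on a component of $\mathrm{Bun}_n\times\mathrm{Bun}_{G'}$, where $G'$ is a product of general linear groups. Twist the first factor by $N$, and put*
$$J=J_n(\pi^*A(N),\pi^*B(N)^\vee),\qquad I=\langle\pi^*A(N),\pi^*B(N)^\vee\rangle.$$
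*There is a constant $\kappa$ such that, for $N\gg0$, $J$ lies in degrees $\le2nN+\kappa$ and $\mathrm{cone}(J\to I)$ lies in degrees $\le2(n-1)N+\kappa$.*

*Proof.* For large $N$, the sheaf $A(N)$ is supported on positive bundles. There $\pi$ is the complement of the zero section in $\mathcal P(E)$, which gives a triangle
$$\Lambda[-1]\to\pi_!\Lambda\to o(\det E)^{-2}.\tag{3.1}$$
So $I$ lies in degrees $\le2nN+\kappa$, and it suffices to bound the cone.

Consider its piece indexed by $k$ and $m+kN$. By (P4), this piece is $J_k$ of translates of $\mathrm{CT}^m_{P!}A$ and $(\mathrm{CT}^m_{P^-!}B)^\vee$, and both constant terms are finite.

The first vanishes unless some bundle in the support of $A$ has a rank $k$ subbundle of degree $m$. This bounds $m$ above. The second vanishes unless some bundle in the support of $B$ has a rank $k$ quotient of degree $m$. This bounds $m$ below. So $m$ runs over a finite set independent of $N$. By induction on $n$, each piece lies in degrees $\le2kN+\kappa$. ∎

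### 3.3 Whittaker sheaves at a divisor

In this subsection we work over a geometric point $C$, so pairings take values in $D(\mathrm{Spd}\,C)$.

Let $\lambda=(D_1,\dots,D_n)$ be a tuple of effective divisors. Let $\mathrm{Bun}^\lambda$ classify bundles with a full flag and isomorphisms $\mathrm{gr}_i\simeq\mathcal O(D_i)$. It is contractible of dimension $|\lambda|=\sum_{i<j}\deg(D_j-D_i)$.

Call $\lambda$ *dominant* if $D_1\le\dots\le D_n$. In that case, pull the $i$-th adjacent extension back along $\mathcal O(D_i)\subset\mathcal O(D_{i+1})$ to get a point of $*/F$. Let $L_\lambda$ be the product of the resulting local systems. Let $\Psi_\lambda^\pm\in D(\mathrm{Bun}_n')$ be the $!$-pushforward of $L_\lambda^{\pm1}[|\lambda|]$.

**Lemma 3.3.1.** *For dominant $\lambda,\mu$, the pairing $\langle\Psi^+_\lambda,\Psi^-_\mu\rangle$ is $\Lambda$ if $\lambda=\mu$ and $0$ otherwise. All constant terms of $\Psi^\pm_\lambda$ vanish.*

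*Proof.* The pairing is an integral over bundles with two flags and a common section. The first steps agree, since both saturate the section.

Suppose the flags and their trivializations agree up to $E_i$. The next steps give two maps $\sigma,\sigma':\mathcal O(D_i)\to E/E_i$. On the extensions of $E/E_i$ by $E_i$, the local system is the character defined by $\sigma-\sigma'$. So the locus $\sigma\ne\sigma'$ contributes nothing, by Lemma 2.4.1. On the locus $\sigma=\sigma'$, the data agree one step further. Only the diagonal survives, and $\Gamma_c(\mathrm{Bun}^\lambda,\Lambda)[2|\lambda|]=\Lambda$.

A stalk of a constant term is an integral over extensions $0\to E'\to E\to E''\to0$ together with a flag on $E$. Stratify by the largest $i\ge1$ with $E_i\subset E'$. Fix the flag up to $E_i$, and fix $E/E_i$ with its flag. What remains is a torsor under the extensions of $E''$ by $E_i$. On it, $L_\lambda$ is the character given by the nonzero map $\mathcal O(D_i)\to E_{i+1}/E_i\to E''$. Apply Lemma 2.4.1. ∎

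Now let $\lambda$ be dominant, and let $\lambda'=(D_i')$ with $D_i'\ge D_i$. Let $\mathcal S$ classify filtered maps $E\to E'$, from a point of $\mathrm{Bun}^\lambda$ to a point of $\mathrm{Bun}^{\lambda'}$, inducing the inclusions on graded pieces. Let $\mathcal T$ classify filtered torsion sheaves $T$ with graded pieces $\mathcal O(D_i')/\mathcal O(D_i)$. The map
$$r:\mathcal S\to\mathrm{Bun}^{\lambda'}\times\mathcal T,\qquad(E\subset E')\mapsto(E',E'/E),$$
is a torsor under the maps $E'\to T$ that strictly lower the filtration. This group is contractible of dimension $h=\sum_i(n-i)\deg(D_i'-D_i)$.

**Lemma 3.3.2.** *If $\lambda'$ is not dominant, then $r_!L_\lambda=0$. If it is, then $r_!L_\lambda=L_{\lambda'}\boxtimes\chi[-2h]$ for a rank one local system $\chi$ on $\mathcal T$, trivial where $T$ is split.*

*Proof.* Translation by an element of the group changes the $i$-th factor of $L_\lambda$ through its component in $\mathrm{Hom}(\mathcal O(D'_{i+1}),\mathrm{gr}_iT)$. This component is restricted to $\mathcal O(D_i)$, and then mapped by
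$$H^0(\mathcal O(D_i'-D_i)/\mathcal O)\to*/F.$$
The restriction map is zero exactly when $D_i'\le D'_{i+1}$. The last map is nontrivial on every nonzero subsheaf. So Lemma 2.4.1 gives the first claim.

Suppose $\lambda'$ is dominant. Lift $\mathcal O(D_i')\to\mathrm{gr}_{i+1}T$ locally to $T_{i+1}/T_{i-1}$, and restrict the lift to $\mathcal O(D_i)$. This gives a section $u_i$ of $\mathcal O(D_i'-D_i)/\mathcal O$. It is independent of the lift, so it depends only on $T$.

The $F$-torsors of splittings that define the $i$-th factors of $L_\lambda$ and $L_{\lambda'}$ differ by the torsor of sections of $\mathcal O(D_i'-D_i)$ with principal part $-u_i$. Thus $L_\lambda=r^*(L_{\lambda'}\boxtimes\chi)$. For split $T$, all the $u_i$ vanish. ∎

### 3.4 The main term

We return to the base $\overline{\mathbf F}_q$. Let $\widetilde{\mathcal Y}$ add to $\mathcal Y$ a full flag of the torsion sheaf. The projection $\mathrm{fl}:\widetilde{\mathcal Y}\to\mathcal Y$ is proper. The map $f:\widetilde{\mathcal Y}\to\mathrm{Div}^d$ is smooth, with trivial dualizing complex. Let $\mathrm{Spr}$ be the pushforward of $\Lambda$ to $\mathcal Y\times\mathrm{Div}^d$.

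The map $\mathrm{fl}$ is small. Indeed, the stack of torsion sheaves with two flags is stratified by relative position into stacks of dimension $0$, each smooth over $\mathrm{Div}^d$. The usual argument ([La], [FS, VI.9]) therefore applies after any smooth base change. It shows that maps between $S_d$-translates of $\mathrm{Spr}$ extend uniquely from the locus of distinct points, and that negative Exts vanish. This can be checked over $\mathbf Z_\ell$ in étale cohomology, since these sheaves are suave and hence $\ell$-complete [HM, §4.3].

So $\mathrm{Spr}$ is $S_d$-equivariant and equivariantly self-dual. On $Q_n$ it is the Satake sheaf of $\mathrm{std}^{\boxtimes d}$, up to an invertible twist.

The functor $\varphi=f_!\mathrm{fl}^*$ thus takes values in $S_d$-equivariant sheaves on $\mathrm{Div}^d$. Its right adjoint is $\mathrm{La}(M)=(\mathrm{fl}_!f^*M)^{S_d}$. Put $\Phi^\pm=\varphi\circ\mathrm{Wh}^\pm$. Up to a fixed invertible twist, and with the appropriate sign convention for $L$, we have $\Phi^+\pi^*A(N)=\Phi_NA$.

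The unit $K\to\mathrm{La}(\varphi K)$ and the projection formula give a map
$$\beta:\langle K,K'\rangle\to\langle\varphi K,\varphi K'\rangle^{S_d}.$$

**Theorem 3.4.1.** *For $A,B\in D(\mathrm{Bun}_n')$, the map $\beta$ is an isomorphism*
$$J_n(A,B)\simeq\langle\Phi^+A,\Phi^-B\rangle^{S_d}.$$

*Proof.* The map $\beta$ is $\Gamma_c$ of a map on $\mathrm{Div}^{(d)}$ that is compatible with base change. So we may work over a geometric point $D=\sum d_xx$. Put $S_D=\prod S_{d_x}$.

Dominant tuples $\lambda$ with sum $D$ correspond to partitions of the $d_x$ with at most $n$ parts. They index irreducible representations $M_\lambda$ of $S_D$.

*(a) Generators.* Stratify the fibre of $Q_n$ over $D$ by the type $\lambda$ of the saturated flag. These strata are the stacks $\mathcal S$ for the pairs $(0,\lambda)$. On each, the map to $\mathcal Y$ factors through $\mathcal T$.

By Lemma 3.3.2, the restriction of $\mathrm{Wh}^\pm A$ to $\mathcal Y_D$ has a finite filtration with graded pieces
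$$\langle A,\Psi^\pm_\lambda\rangle\otimes\Xi^\pm_\lambda.$$
Here $\lambda$ is dominant with sum $D$, and $\Xi_\lambda^\pm$ does not depend on $A$. So it suffices to treat $(K,K')=(\Xi^+_\lambda,\Xi^-_\mu)$.

Applying this filtration at all geometric points, Lemma 3.3.1 gives $\mathrm{Wh}^\pm\Psi_\lambda^\mp=\Xi^\pm_\lambda$. Proposition 3.1.1(2) then gives
$$\langle\mathrm{Wh}^+A',\Xi^-_\mu\rangle\simeq\langle A',\Psi_\mu^+\rangle,\quad\text{naturally in }A'\in D(\mathfrak M'_n).\tag{3.2}$$
In particular $\langle\Xi^+_\lambda,\Xi^-_\mu\rangle=\delta_{\lambda\mu}\Lambda$.

*(b) The Casselman–Shalika formula.* The stalk of $\Phi^\pm A$ at an ordering of $D$ is $\langle A,\Theta^\pm\rangle$, where $\Theta^\pm$ is obtained from $\Psi_0^\pm$ by $d$ successive upper modifications. Schur–Weyl duality gives $\Theta=\bigoplus M_\lambda\otimes\Theta_\lambda$. Here $\Theta_\lambda$ is the pushforward of $L\otimes\mathrm{IC}_\lambda$ from $Q_n$. We claim that $\Theta_\lambda\simeq\Psi_\lambda$.

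Apply Lemma 3.3.2 to a single modification at $x$ in position $i$. Then $\mathcal T$ is a point, and
$$|\lambda'|-|\lambda|=(n-1)-2(n-i).$$
So a modification, normalized by $[n-1]$, sends $\Psi_\lambda$ to an extension of the $\Psi_{\lambda'}$ with $\lambda'$ dominant. Thus $\Theta$ has a filtration in which $\Psi_\mu$ occurs $f_\mu$ times, where $f_\mu=\dim M_\mu$ counts standard tableaux. It follows that $m_\mu=\langle\Theta^+,\Psi^-_\mu\rangle$ is an extension of $f_\mu$ copies of $\Lambda$. In particular $\wedge^{f_\mu+1}m_\mu=0$.

Next, $\mathrm{IC}_\lambda$ is pulled back from the stack of torsion sheaves. So Lemma 3.3.2 also filters $\Theta_\lambda$, with pieces $\Psi_\mu\otimes m_{\lambda\mu}$. By Lemma 3.3.1, $m_\mu=\bigoplus_\lambda M_\lambda\otimes m_{\lambda\mu}$.

The stratum of type $\lambda$ meets the support of $\mathrm{IC}_\lambda$ in the open cell of the Schubert variety. There $T$ is split and $\mathrm{IC}_\lambda=\Lambda[|\lambda|]$. The split locus in $\mathcal T$ is the classifying stack of a unipotent group of dimension $h$. Hence $m_{\lambda\lambda}=\Lambda$.

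So $m_\mu=\Lambda^{f_\mu}\oplus R$, where $R$ collects the terms with $\lambda\ne\mu$. But $R$ is a summand of $\wedge^{f_\mu+1}m_\mu=0$. This proves the claim, and it gives $\varphi\,\Xi_\lambda^\pm\simeq M_\lambda$.

*(c) Conclusion.* By (a) and (b), the source and target of $\beta$ are both $\delta_{\lambda\mu}\Lambda$. For $\lambda=\mu$, the map is $\langle u,\Xi^-_\lambda\rangle$, where $u:\Xi^+_\lambda\to\mathrm{La}(M_\lambda)$ is the unit.

The restriction of $\mathrm{Wh}^!\mathrm{La}(M_\lambda)$ to $\mathrm{Bun}_n'$ is $\Theta^-_\lambda\simeq\Psi^-_\lambda$. This gives a map $\Psi_\lambda^-\to\mathrm{Wh}^!\mathrm{La}(M_\lambda)$ that is an isomorphism over $\mathrm{Bun}'_n$. Applying $\mathrm{Wh}^+$ yields $v:\Xi^+_\lambda\to\mathrm{La}(M_\lambda)$, and $\langle v,\Xi_\lambda^-\rangle$ is an isomorphism by (3.2).

By adjunction, $v$ factors through $u$. So $\beta$ is a split injection $\Lambda\to\Lambda$. The endomorphism ring of the unit is commutative, so $\beta$ is an isomorphism. ∎

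## 4. Full faithfulness

### 4.1 Proof of Theorem 1.1.2

Put $A'=\pi^*A(N)$ and $B'=\pi^*\big(B(N)^\vee\otimes o(\det E)^2\big)$. For $N\gg0$ there are isomorphisms
$$H^{-i}\langle A,B^\vee\rangle\simeq H^{-i}\langle A',B'\rangle\simeq H^{-i}J_n(A',B')\simeq H^{-i}\langle\Phi^+A',\Phi^-B'\rangle^{S_d}.$$
The first comes from (3.1). The second is Proposition 3.2.1, shifted by $2d$. The third is Theorem 3.4.1.

The stack of flags $\mathcal O_n=E^0\subset\dots\subset E^d=E$ is an iterated projective bundle over $\mathrm{Div}^d\times*/U(F)$. Its relative dualizing complex is $o(\mathcal O(D))^{2(n-1)}$. Poincaré duality and Lemma 2.2.1 therefore give, equivariantly,
$$\Phi^-B'\simeq(\Phi^+\pi^*B(N))^\vee\otimes o(\mathcal O(D))^2.$$
The last factor is the dualizing complex of $\mathrm{Div}^d$. Taking linear duals, we obtain an isomorphism
$$\theta:\mathrm{Ext}^i(A,B)\simeq\mathrm{Ext}^i(\Phi_NA,\Phi_NB)^{S_d},$$
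natural in $A$ and $B$.

We need not identify $\theta$. Apply it in degree $0$ to the endomorphisms of $A\oplus B[i]$, and put $t=\theta(1)$. Naturality gives $\theta(g)=\Phi_N(g)t=t\Phi_N(g)$. Since $\theta$ is surjective, $t$ is invertible. So $\Phi_N$ is bijective on these endomorphisms, which proves the theorem. ∎

### 4.2 Passing to the limit

From now on fix a component $X$, and work in $\mathcal D_X$. For a maximal ideal $z\subset Z$, let $\mathrm{Kos}_z$ be the Koszul complex on a set of generators.

Define
$$\Gamma_N\mathcal F=\Gamma(X,\mathcal V^{\otimes d}\otimes(\det\mathcal V)^{-N}\otimes\mathcal F),$$
a representation of $\mathsf W^d\rtimes S_d$. By (P2) and Lemma 2.2.1, $\Phi_N=\Gamma_N\circ c$. The functor $\Gamma_N$ has the left adjoint
$$L_NM=(M\otimes\mathcal V^{\vee\otimes d}\otimes(\det\mathcal V)^N)_{\mathsf W^d\rtimes S_d},$$
where the coinvariants are derived.

**Lemma 4.2.1.** *Suppose the centre of $\mathrm{GL}_n$ acts on $\mathcal V\otimes\mathcal F$ with weight $1-d_0$, normalized so that $\mathcal V$ has weight $1$. Then the counits exhibit $\mathcal F$ as a sequential colimit of the $L_N\Gamma_N\mathcal F$.*

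*Proof.* On $X\times X$ put $\mathcal E=(\mathcal V_1\otimes\mathcal V_2^\vee)_{\mathsf W}$ and $\mathcal L=\det\mathcal V_1^{-1}\otimes\det\mathcal V_2$. The kernel of $L_N\Gamma_N$ is $\mathrm{Sym}^d\mathcal E\otimes\mathcal L^N$.

The derived stack $\mathrm{Spec}\,\mathrm{Sym}\,\mathcal E$ classifies $\mathsf W$-equivariant maps $\mathcal V_1\to\mathcal V_2$. The determinant is a section of $\mathcal L$ of degree $n$ on it. By (P2), the locus where it is invertible is the diagonal $X\to X\times X$. Hence
$$\Delta_*\mathcal O=\operatorname{colim}_N\ \mathrm{Sym}\,\mathcal E\otimes\mathcal L^N.$$
The maps to $\Delta_*\mathcal O$ are given by evaluation, so they induce the counits. Now take the part of weight $d_0$ in the first variable. ∎

**Theorem 4.2.2.** *For $A\in\mathcal D_X$ and compact $B\in\mathcal D_X$, we have $\mathrm{RHom}(A,B)\simeq\mathrm{RHom}(cA,cB)$.*

*Proof.* First let $A,B$ be finite. Sheaves on different components of $\mathrm{Bun}_n$ go to different central weights, so we may assume both lie in degree $d_0$. Lemma 4.2.1 gives
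$$\mathrm{RHom}(cA,cB)=\lim_N\mathrm{RHom}(\Phi_NA,\Phi_NB).$$
By Theorem 1.1.2, in each degree this tower is eventually constant with value $\mathrm{Ext}^i(A,B)$.

Put $C_A=\mathrm{cone}(acA\to A)$. We must show $\mathrm{RHom}(C_A,B)=0$. Suppose $B$ is finite and killed by a power of $z$, and $A$ is compact. Then $A\otimes\mathrm{Kos}_z$ is finite, so $\mathrm{RHom}(C_A,B)\otimes\mathrm{Kos}_z=0$. Since $z$ acts nilpotently, $\mathrm{RHom}(C_A,B)=0$. Passing to colimits gives the result for all $A$ and all finite $B$.

Finally let $B$ be compact. Write $C_A$ as a filtered colimit of compact objects $C_j$. Let $K$ be the colimit of the $Z$-duals of the perfect complexes $\mathrm{RHom}(C_j,B)$. Then, for every $M\in D(Z)$,
$$\mathrm{RHom}(C_A,B\otimes_ZM)=\mathrm{RHom}_Z(K,M).$$
Let $\Lambda'$ be an algebraic closure of any residue field of $Z$. The sheaf $B\otimes_Z\Lambda'$ is finite over $\Lambda'$. The finite case, with coefficients $\Lambda'$, gives $K\otimes_Z\Lambda'=0$. As $Z$ is noetherian, $K=0$. ∎

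Put $\mathcal C=c(\mathcal D_X^\omega)$. It is a thick subcategory of $\mathrm{QCoh}(X)$, stable under tensoring with perfect complexes. Its $\mathrm{RHom}$'s are perfect over $Z$.

## 5. Spectral results

### 5.1 Fibres at closed points

Decomposing Weil–Deligne representations by inertial type gives the standard description ([DHKM], [BCHN])
$$X=\{(g,e)\in H\times\mathfrak h:\mathrm{Ad}(g)e=\mathbf qe\}/H.$$
Here $H=\prod\mathrm{GL}_{m_j}\subset\mathrm{GL}_n$, and $\mathbf q$ acts on each factor of $\mathfrak h$ by a positive power of $q$. We have $Z=\mathcal O(H)^H$.

The embedding $i:X\to Y=(H\times\mathfrak h)/H$ is regular, cut out by a section of $\mathfrak h$, and $Y$ is smooth. Over each maximal ideal $z$ there is a unique closed point $y=(s,0)$, with $s$ semisimple. Its stabilizer $H_y$ is reductive.

For $K\in\mathrm{QCoh}(Y)$, write $K|_y$ for its derived restriction to $BH_y$. For $\mathcal F$ on $X$, put $\mathcal F|_y=(i_*\mathcal F)|_y$. For a representation $\sigma$ of $H_y$, let $P_\sigma$ be $i^*$ of its pushforward to $Y$. This is a perfect complex supported at $y$. Call a complex *$y$-torsion* if a power of the ideal of $y$ in $\mathcal O(Y)$ kills it.

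**Lemma 5.1.1.**

1. *The complex $i^*i_*\mathcal F$ lies in the thick $\mathrm{Perf}(X)$-submodule generated by $\mathcal F$. The complex $i_*\mathcal F$ is a retract of $i_*i^*i_*\mathcal F$.*
2. *We have $\mathrm{RHom}_{H_y}(\mathcal F|_y,\sigma\otimes\mathcal G|_y)=\mathrm{RHom}(i^*i_*\mathcal F,\mathcal G\otimes P_\sigma)$.*
3. *If $K'\in\mathrm{Perf}(Y)$ is $y$-torsion and $K|_y=0$, then $\mathrm{RHom}(K,K')=0$.*
4. *If $K$ is $y$-torsion and $K|_y$ is finite-dimensional, there is a map from $K$ to a $y$-torsion perfect complex that is an isomorphism at $y$.*

*Proof.* For (1), the Postnikov filtration of $\mathcal O_{X\times_YX}$ filters $i^*i_*\mathcal F$ with pieces $\mathcal F\otimes\wedge^j\mathfrak h^\vee[j]$. Also, $i_*i^*i_*\mathcal F$ is the tensor product of $i_*\mathcal F$ with the Koszul complex of a section that vanishes on $X$. Part (2) is adjunction and the projection formula.

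Let $Y_k$ be the infinitesimal neighbourhoods of $BH_y$. Let $\widehat Y$ be the base change of $Y$ to the completion of $\mathcal O(Y)$ at $y$. Coherent completeness [AHR, Theorem 1.3] gives $\mathrm{Coh}^\heartsuit(\widehat Y)=\lim\mathrm{Coh}^\heartsuit(Y_k)$. The same then holds for perfect complexes: cover the top cohomology by a vector bundle, which is projective, and iterate.

In (3) we therefore have $K'=\lim K'|_{Y_k}$, and each term is an extension of complexes on $BH_y$. In (4), the $K|_{Y_k}$ are perfect, so their limit is perfect on $\widehat Y$. It is $y$-torsion, hence perfect on $Y$. ∎

By (1) and (2), $\mathrm{RHom}_{H_y}(\mathcal F|_y,\mathcal F|_y)$ is finite-dimensional for $\mathcal F\in\mathcal C$. Since $H_y$ is linearly reductive,
$$\mathcal F|_y\text{ has finite total dimension for all }\mathcal F\in\mathcal C.\tag{5.1}$$

### 5.2 The structure sheaf

**Theorem 5.2.1.** *The unit $\mathcal O_X\to\mathcal A:=c\mathcal W$ is an isomorphism. Hence $ca\simeq\mathrm{id}$ and $\mathrm{Perf}(X)\subset\mathcal C$.*

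*Proof.* Let $\mathcal E$ be the cone. By Theorem 4.2.2, $\mathrm{RHom}(\mathcal E,\mathcal G)=0$ for all $\mathcal G\in\mathcal C$. For perfect $P$, the complex $\Gamma(P\otimes\mathcal E)$ is perfect over $Z$. So it suffices to show $\mathcal E\otimes\mathrm{Kos}_z=0$ for every $z$.

*(a) This holds if $\mathcal A|_y\neq0$.* By Lemma 5.1.1(1) and (2), $\mathrm{RHom}(\mathcal E|_y,\sigma\otimes\mathcal A|_y)=0$ for all $\sigma$. So $\mathcal E|_y=0$.

By part (3) of that lemma, the triangle $i_*\mathcal O\to i_*\mathcal A\to i_*\mathcal E$ splits after tensoring with $\mathrm{Kos}_z$. Thus $i_*\mathcal E\otimes\mathrm{Kos}_z$ is a retract of $i_*\mathcal A\otimes\mathrm{Kos}_z$. By part (1), it has no nonzero maps to that complex. So it vanishes.

*(b) The generic case.* For generic $z$, the fibre of $X$ over $z$ is the single point $y$. By (P3), $\mathcal W\otimes\mathrm{Kos}_z\ne0$. So $\mathcal A\otimes\mathrm{Kos}_z\neq0$, and therefore $\mathcal A|_y\ne0$. By (a), every $\Gamma(P\otimes\mathcal E)$ is $Z$-torsion.

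*(c) We have $\mathcal A|_y\neq0$ for every $y=(s,0)$.* Choose a Borel subgroup $B_H=T_HU_H$ of $H$, with $s\in T_H$, such that $\mathrm{Ad}(s)-\mathbf q$ is invertible on $\mathfrak b_H$. This is possible because $q$ is not a root of unity. Form the derived fibre products
$$\widetilde X=X\times_{H/H}B_H/B_H,\qquad\widetilde X_s=X\times_{H/H}sU_H/B_H.$$
Pushforward from either one to $X$ preserves perfect complexes.

For a character $\xi$ of $T_H$, the complex $\Gamma(\widetilde X,\mathcal O(\xi)\otimes\mathcal A)$ is perfect over $\mathcal O(T_H)$. By (b), its rank is that of $\Gamma(\widetilde X,\mathcal O(\xi))$. This rank is $\delta_{\xi,0}$, since $\widetilde X$ is $T_H\times BT_H$ over a dense open subset of $T_H$.

Specialize at $s$. For a perfect complex $K$ on $sU_H/B_H$, we find that $\chi(\widetilde X_s,K\otimes\mathcal A)$ is the constant term of
$$[K]\in K_0(sU_H/B_H)=\mathbf Z[X^*(T_H)].$$

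Let $\Sigma\subset sU_H$ be the closed smooth $B_H$-orbit of $s$. On $\widetilde X_s$, let $P$ be the tensor product of $\mathcal O_\Sigma(\xi)$ with the Koszul complex of the section $e\bmod\mathfrak b_H$ of $\mathfrak h/\mathfrak b_H$. On its support, $g$ is conjugate to $s$ and $e\in\mathfrak b_H$, which forces $e=0$. So $P$ is supported over $y$.

The terms of $P$ come from $sU_H/B_H$. Their alternating sum is $[\xi]\prod(1-[\alpha])$, with $\alpha$ running over a collection of roots. This class is nonzero, so for a suitable $\xi$ its constant term is nonzero. Then $\Gamma(P\otimes\mathcal A)\neq0$, which is impossible if $\mathcal A|_y=0$. ∎

### 5.3 Coherence

**Theorem 5.3.1.** *We have $\mathcal C\subset\mathrm{Coh}(X)$.*

*Proof.* Let $\mathcal F\in\mathcal C$. By Lemma 5.1.1(1), the complex $i^*i_*\mathcal F$ lies in $\mathcal C$, and it suffices to show that it is perfect.

First suppose a power of $z$ kills $\mathcal F$. By (5.1) and Lemma 5.1.1(4), there is a triangle $K\to i_*\mathcal F\to K'$ with $K'$ perfect and $y$-torsion, and $K|_y=0$. By Theorem 5.2.1, $i^*K=cA$ for a finite sheaf $A$.

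For perfect $P$ on $X$ we have $\mathrm{RHom}(A,aP)=\mathrm{RHom}(K,i_*P)$. This complex vanishes after tensoring with $\mathrm{Kos}_z$, by Lemma 5.1.1(3), so it vanishes. Dualizing gives $\mathrm{RHom}(T_V\mathbf D\mathcal W,\mathbf DA)=0$ for all $V$. Thus $c_{\psi^{-1}}\mathbf DA=0$, and $A=0$ by Theorem 4.2.2. So $i^*i_*\mathcal F=i^*K'$ is perfect.

For general $\mathcal F$, we now know that $\mathcal F\otimes\mathrm{Kos}_z$ is coherent. Each $H$-isotypic part of each $H^j(\mathcal F)$ is finite over $Z$. For $t\in z$, the quotient $H^j(\mathcal F)/t$ embeds in $H^j(\mathrm{cone}(t))$. Induct on the generators of $z$, applying Nakayama's lemma to the isotypic parts. This shows that the localization $\mathcal F_z$ is bounded and coherent.

Choose $K'\in\mathrm{Perf}(Y)$ and a map $K'\to i_*\mathcal F$ that is an isomorphism after localizing at $z$. The cone of $i^*K'\to i^*i_*\mathcal F$ lies in $\mathcal C$ and vanishes at $z$. Its endomorphisms are perfect over $Z$, so by Nakayama's lemma it vanishes on a neighbourhood of $z$. Hence $i^*i_*\mathcal F$ is perfect locally on $\mathrm{Spec}\,Z$. ∎

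## 6. Essential surjectivity

Fix $y$ and $z$. Constants $\kappa$ may depend on $y$, but never on $b$.

### 6.1 Weights of fibres

The *size* of an irreducible representation of $H_y$ is the least $|\mu|$ such that it occurs in the fibre of the tautological bundle $\mathcal V_\mu$ at $y$.

**Proposition 6.1.1.** *There is a constant $\kappa$ such that, for all $b$ and all compact $\Pi\in D(G_b(F))_X$, every constituent of $c(i_{b!}\Pi)|_y$ has size at most $|b|+\kappa$.*

*Proof.* We induct on the integer $|b|$. Up to twisting by $\mathcal O(1)$, which does not change sizes, finitely many $b$ have all consecutive slopes differing by at most $1$. For each of them, $D(G_b(F))_X$ has a compact generator by (P3). By (5.1), we can choose $\kappa$ to work for all these $b$.

Otherwise $E_b=E_1\oplus E_2$, where the slopes of $E_1(-1)$ exceed those of $E_2$. Let $k$ be the rank of $E_1$, and let $b'$ correspond to $E_1(-1)\oplus E_2$. Then $G_{b'}=G_b$ and $|b'|=|b|-k(n-k)$.

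Let $T$ be the minuscule Hecke operator which, at $E$, integrates over $E(-x)\subset E'\subset E$ with $E/E'$ of length $k$. Such a modification raises the degree of a rank $j$ subbundle by at most $\min(j,k)$. So $Ti_{b'!}\Pi'$ is supported at $b$ and at points $b''$ with $|b''|<|b|$.

For $E=E_b$, comparing degrees shows that $E'\simeq E_{b'}$ exactly when $E'\cap E_1=E_1(-x)$. These $E'$ form an affine space, and the graded pieces of their Harder–Narasimhan filtrations are constant on it. So $i_b^*Ti_{b'!}$ is a shift and a twist by a character, as in [FS, IX.7].

Hence, for a suitable compact $\Pi'$, there is a triangle
$$A\to Ti_{b'!}\Pi'\to i_{b!}\Pi,$$
with $A$ compact and supported where $|b''|<|b|$. On the spectral side, $T$ is tensoring with $\wedge^k\mathcal V^\vee$. This raises sizes by at most $k(n-k)$. Apply the induction hypothesis to the first two terms. ∎

### 6.2 Uniform bounds

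**Proposition 6.2.1.** *There is a constant $\kappa$ such that the following hold for all $b$.*

1. *If $M\in D(G_b(F))_X$ lies in degrees $\ge0$, then $c(i_{b!}M)_z$ lies in degrees $\ge-|b|-\kappa$.*
2. *If $\Pi\in D(G_b(F))_X$ is finitely generated projective, then $c(i_{b\sharp}\Pi)_z$ lies in degrees $\le-|b|+\kappa$.*

*Proof.* (1) The blocks are noetherian of finite global dimension. So $M$ is a filtered colimit of compact objects in degrees $\ge0$, and we may assume $M$ is compact.

Put $A_0=a(P_{\mathbf 1}^\vee)$, a fixed compact object. We have
$$\mathrm{RHom}_{H_y}(\mathcal V_\mu,c(i_{b!}M)|_y)=\mathrm{RHom}(T_{V_\mu}A_0,i_{b!}M).$$
By Lemma 2.3.1, this lies in degrees $\ge-|\mu|-\kappa$. By Proposition 6.1.1, the $\mu$ with $|\mu|\le|b|+\kappa$ detect every constituent of the fibre. So, after enlarging $\kappa$, the fibre lies in degrees $\ge-|b|-\kappa$.

The complex $i_*c(i_{b!}M)$ is perfect on $Y$, so the same bound holds near $y$. Every neighbourhood of $y$ in $X$ contains the preimage of a neighbourhood of $z$.

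(2) Put $\mathcal G=c(i_{b\sharp}\Pi)$. For every $V$, Theorems 4.2.2 and 5.2.1 and duality give
$$\Gamma(V\otimes\mathcal G^\vee)=\mathrm{RHom}(i_{b\sharp}\Pi,T_V\mathcal W)=\mathrm{RHom}(T_{V'}\mathbf D\mathcal W,i_{b!}\Pi')[-2|b|]$$
for some $V'$. Apply (1) for $\psi^{-1}$ at the contragredient of $z$. It shows that $\mathcal G^\vee_z$ lies in degrees $\ge|b|-\kappa$. Since $X$ is Gorenstein and $\mathcal G$ is coherent, dualizing again proves (2). ∎

### 6.3 Conclusion

**Theorem 6.3.1.** *We have $\mathcal C=\mathrm{Coh}(X)$.*

*Proof.* Let $\mathcal F$ be coherent, in degrees $\ge0$. Since $c$ preserves colimits, it has a right adjoint $t$. From $ca\simeq\mathrm{id}$ we get $ct\simeq\mathrm{id}$. Put $B=t(\mathcal F_z)$. This sheaf is local at $z$, and $cB=\mathcal F_z$.

For finitely generated projective $\Pi$ we have
$$\mathrm{RHom}(\Pi,i_b^*B)=\mathrm{RHom}(c(i_{b\sharp}\Pi)_z,\mathcal F_z).$$
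By Proposition 6.2.1(2), $i_b^*B$ lies in degrees $\ge|b|-\kappa$. By Proposition 6.2.1(1), $c(i_{b!}i_b^*B)$ then lies in degrees $\ge-2\kappa$, *independently of $b$*.

Write $B=\operatorname{colim}B_{\mathcal U}$, where $B_{\mathcal U}$ is the extension by zero of its restriction to a quasicompact open $\mathcal U$. The complexes $cB_{\mathcal U}$ are uniformly bounded below. Since $\mathcal F$ is coherent, the localization map $\mathcal F\to\mathcal F_z=cB$ factors through some $cB_{\mathcal U}$.

Let $R$ be the colimit-preserving extension of the functor $\mathrm{RHom}(\mathcal F,c(-))$ from compact objects. The natural map $R(B')\to\mathrm{RHom}(\mathcal F,cB')$ is an isomorphism for $B'=i_{b!}M$ with $M$ bounded below. Indeed, such an $M$ is a filtered colimit of compact objects with a common lower bound, and $c\,i_{b!}$ has bounded amplitude for fixed $b$.

So the map is also an isomorphism for the finite extension $B_{\mathcal U}$ of such objects. Thus the localization map factors as
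$$\mathcal F\to cA\to\mathcal F_z$$
with $A$ compact.

Both $\mathcal F$ and $cA$ are coherent, so we can clear denominators. This gives $h\in Z\setminus z$ such that $h\cdot\mathrm{id}_{\mathcal F}$ factors through $cA$.

The elements $h\in Z$ for which $h\cdot\mathrm{id}_{\mathcal F}$ factors through an object of $\mathcal C$ form an ideal. We have shown that it lies in no maximal ideal, so it contains $1$. Hence $\mathcal F$ is a retract of an object of $\mathcal C$, and $\mathcal F\in\mathcal C$. ∎

*Proof of Theorem 1.1.1.* Theorems 4.2.2 and 6.3.1 give $c:\mathcal D_X^\omega\simeq\mathrm{Coh}(X)$ for every component $X$. This equivalence is $\mathrm{Perf}(X)$-linear, and it sends $\mathcal W$ to $\mathcal O_X$ by Theorem 5.2.1. Take the sum over $X$ and ind-complete. ∎
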